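\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}

\newcommand{\FO}{\textup{FO}}
\newcommand{\PSPACE}{\textsc{Pspace}}
\newcommand{\EXPTIME}{\textsc{Exptime}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Acc}{\operatorname{Acc}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Separating Regular Languages with First-Order Logic\\ in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two languages are first-order separable if some first-order sentence is true on
all words of one and false on all words of the other. For regular languages,
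Place and Zeitoun gave an exponential-time test and built separators of
exponential quantifier rank and doubly exponential size. They conjectured that
the problem is \EXPTIME-complete.

We prove that it is \PSPACE-complete, for automata and for semigroups alike. We
also show that small separators suffice. If two separable languages are
recognized by a nondeterministic automaton with $n$ states, then a separator of
polynomial size can be computed in polynomial time, there is a separator of
quantifier rank $O(n\log n)$, and there is a separator in $\Sigma_n$. The level
$\Sigma_n$ is exactly optimal, and the rank is optimal up to the logarithmic
factor. The results on complexity, size and rank extend to infinite words.
\end{abstract}

\section{Introduction}

This paper is about the cost of the \emph{separation problem} for first-order
logic (\FO). The input consists of two regular languages $L_0$ and $L_1$, and
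the question is whether some \FO-definable language contains $L_0$ and avoids
$L_1$. When $L_1$ is the complement of $L_0$, this is the question of
\FO-definability. Two costs are of interest: that of deciding whether a
separator exists, and that of the separator itself.

\head{First-order logic.} Sch\"utzenberger's theorem~\cite{Sch} gives a test for
definability. Separation is decidable by Henckell's computation of aperiodic
pointlike sets~\cite{Hen}, as Almeida observed~\cite{Alm}. Place and
Zeitoun~\cite{PZ16} gave a direct and quantitative proof. For languages over $A$
recognized by a semigroup $S$, they decide separability in \EXPTIME{} and build a
separator of quantifier rank at most $|A|2^{|S|^2}$ and of doubly exponential
size. They conjecture that the problem is \EXPTIME-complete, and they ask whether
the bounds on rank and size are tight. They later proved that automata and monoids
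give problems of the same complexity, lying between \PSPACE{} and
\EXPTIME~\cite{PZ18}. To our knowledge, these were the best bounds available.

\head{Contributions and main ideas.} We start from a nondeterministic automaton
with $n$ states. This includes the case of a semigroup, with $n=|S|+1$.
\begin{itemize}
\item Separability is in \PSPACE, hence \PSPACE-complete. The conjecture above is
  therefore false unless $\PSPACE=\EXPTIME$.
\item Separable languages have a separator of rank $O(n\log n)$, whatever the
  alphabet. Rank $n-1$ can be necessary.
\item They have a separator of polynomial size, which can be computed in
  polynomial time.
\item They have a $\Sigma_n$ separator, and $\Sigma_{n-1}$ does not always suffice.
\end{itemize}

We keep Henckell's saturation procedure, but we run it on binary relations over
the states and we measure these relations by their \emph{fooling sets}. Whenever
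the specifically first-order operation of the procedure produces something new,
the largest fooling set shrinks. So this operation is nested at most $n$ times,
which gives the space bound.

Separators are built by descending a chain of ideals. Each step of the descent
costs six nested quantifiers and one alternation. Giving suitable weights to
fooling sets produces a chain of only $O(n\log n)$ steps, although the monoid may
have exponentially many $\mathcal J$-classes. Counting only the size of fooling
sets produces the optimal alternation level.

\head{Related work.} Other proofs of Henckell's theorem appear
in~\cite{HRS,vGS}, and~\cite{KWZ} is a recent survey of separation. The saturation
procedure, its soundness and Lemma~\ref{lem:H} below are adapted
from~\cite{Hen,PZ16}. The \PSPACE{} lower bound is due to Cho and Huynh~\cite{CH}
for automata and to Place and Zeitoun~\cite{PZ18} for monoids.

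Several of our tools come from elsewhere. Bounding nested iterations by counting
the components of an idempotent is a method from the study of limitedness, see
Leung~\cite{Leu} and Kirsten~\cite{Kir}. Jecker~\cite{Jec} bounded chains of
regular $\mathcal J$-classes of Boolean matrices, and Gimbert, Mascle and
Totzke~\cite{GMT} used this to obtain shallow factorizations and a
polynomial-space algorithm for a flow problem. Fooling sets are a classical tool
for lower bounds on automata~\cite{Bir}. Describing a word by a prefix, a suffix
and forbidden factors is the idea of Sch\"utzenberger's proof. Formulas are
compressed by the method of Ferrante, Rackoff and Solovay~\cite{FR,BJ}. Our lower
bound on separators is a variant of the proof that the dot-depth hierarchy is
strict~\cite{BK,Tho}, with a pumping argument of the kind used in~\cite{PZ19}.

\head{Paper outline.} Sections~\ref{sec:prelim} and~\ref{sec:fo} fix the
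terminology and state the main theorem. Section~\ref{sec:algo} presents the
algorithm and bounds its space. Section~\ref{sec:sound} proves it sound.
Section~\ref{sec:complete} proves it complete, together with the bounds on rank
and size. Section~\ref{sec:alt} treats alternation and lower bounds, and
Section~\ref{sec:inf} treats infinite words.

\section{Preliminaries}\label{sec:prelim}

This section collects what we need about automata, monoids and fooling sets.

\head{Automata and relations.} Fix a nondeterministic finite automaton (NFA) over
a finite alphabet $A$, with a set $Q$ of $n\ge2$ states. It \emph{recognizes}
$L_0,L_1\subseteq A^*$ if each of these languages is accepted for some choice of
initial and final states. Two separate automata are handled by taking their
disjoint union. A morphism into a semigroup $S$ is handled by its Cayley graph,
which has $|S|+1$ states.

A \emph{relation} is a subset of $Q\times Q$. Relations form a monoid under
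composition from left to right, and this product is monotone for inclusion. Let
$\alpha(w)$ be the set of pairs $(p,q)$ such that $w$ labels a path from $p$ to
$q$. Then $\alpha$ is a morphism. Let $C_i$ be the set of pairs made of an initial
and a final state for $L_i$, so that $w\in L_i$ if and only if $\alpha(w)$ meets
$C_i$.

Fix $\omega\ge1$ such that $s^\omega$ is idempotent for every relation $s$, and put
\[
  s^\sharp=\bigcup_{i\ge\omega}s^i .
\]
The sequence $(s^i)_{i\ge\omega}$ is periodic. Hence
$s^\sharp=\bigcup_{i\ge m}s^i$ for every $m\ge\omega$, and $s^\sharp$ is idempotent.

\head{Ideals.} An \emph{ideal} of a monoid $M$ is a possibly empty set
$I\subseteq M$ with $MIM\subseteq I$. Two elements $s,t$ are in the same
\emph{$\mathcal H$-class} if $sM=tM$ and $Ms=Mt$. We use Green's lemma in the
following form~\cite{Pin}: if $s$ and $sg$ lie in the same $\mathcal H$-class, then
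right multiplication by $g$ permutes that class.

\head{Fooling sets.} A \emph{fooling set of size $r\ge0$} of a relation $s$ is a
pair $(\bar p,\bar q)$ of $r$-tuples of states such that
\begin{itemize}
\item $(p_i,q_i)\in s$ for all $i$, and
\item for $i\ne j$, at least one of $(p_i,q_j)$ and $(p_j,q_i)$ is not in $s$.
\end{itemize}
Both tuples are then \emph{injective}, that is, without repeated entries. Let
$\nu(s)\le n$ be the largest size of a fooling set of $s$. A fooling set is
\emph{maximal} if appending a further pair of states never gives a fooling set.

\begin{fact}\label{f:restrict}
Let $(\bar p,\bar q)$ be a fooling set of $s_1\cdots s_m$. There are tuples
$\bar p=\bar z_0,\bar z_1,\dots,\bar z_m=\bar q$ such that
$(\bar z_{l-1},\bar z_l)$ is a fooling set of $s_l$ for each $l$. In particular,
$\nu(s_1\cdots s_m)\le\nu(s_l)$.
\end{fact}

\begin{proof}
For each $i$, choose a path from $p_i$ to $q_i$ through $s_1,\dots,s_m$. Let
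$\bar z_l$ list the states of these paths after $l$ steps. If some $s_l$ allowed
one to cross from path $i$ to path $j$ and also from path $j$ to path $i$, the
product would contain both $(p_i,q_j)$ and $(p_j,q_i)$.
\end{proof}

We say that $(\bar p,\bar q)$ \emph{restricts} to these fooling sets.

\begin{fact}\label{f:maximal}
Let $(\bar p,\bar q)$ be a maximal fooling set of $s$. If a relation $t$ contains
all pairs $(q_i,p_i)$, then $s\subseteq sts$.
\end{fact}

\begin{proof}
Let $(p,q)\in s$. This pair cannot be appended, so $s$ contains $(p,q_i)$ and
$(p_i,q)$ for some $i$. Now follow the path $p,q_i,p_i,q$.
\end{proof}

\section{First-Order Logic and Separation}\label{sec:fo}

\head{First-order logic.} Formulas speak about the positions of a word, using the
order $<$ and one unary predicate per letter. The \emph{rank} of a formula is its
depth of quantifier nesting. A formula is $\Sigma_m$ if, once negations are pushed
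to the atoms, the quantifiers along every branch match the pattern
$\exists^*\forall^*\exists^*\cdots$ with $m$ factors. On nonempty words this agrees
with the usual definition by prenex forms. We apply the same terms to the
languages defined. We write $u\equiv_k v$ if $u$ and $v$ satisfy the same sentences
of rank at most $k$. The following facts are standard, see~\cite{Str}.

\begin{fact}\label{f:logic}
Let $k\ge0$ and $m\ge1$.
\begin{enumerate}
\item Languages of rank at most $k$ are closed under Boolean operations. The
  concatenation of two of them has rank at most $k+1$.
\item $\Sigma_m$ languages are closed under union, intersection and
  concatenation. Their complements are $\Sigma_{m+1}$.
\item The equivalence $\equiv_k$ is compatible with finite and infinite
  concatenation, and $w^i\equiv_k w^j$ for all $i,j\ge2^k$.
\end{enumerate}
\end{fact}

\head{Separation.} A \emph{separator} is a sentence that is true on every word of
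$L_0$ and false on every word of $L_1$. The two languages are
\emph{\FO-separable} if they have one. Our main result is the following.

\begin{theorem}\label{th:main}
Let $L_0$ and $L_1$ be recognized by an NFA with $n\ge2$ states.
\begin{enumerate}
\item Deciding whether $L_0$ and $L_1$ are \FO-separable is \PSPACE-complete. The
  same holds when the input is a morphism into a finite semigroup or monoid.
\item If they are \FO-separable, they have a separator of rank at most
  $6n\log_2(n+1)+8$.
\item One can compute in polynomial time a sentence which is a separator whenever
  they are \FO-separable.
\item If they are \FO-separable, they have a $\Sigma_n$ separator.
\end{enumerate}
\end{theorem}

Items 2, 3 and 4 are achieved by different sentences. The next theorem shows that
Item 4 is optimal and that Item 2 is nearly so.

\begin{theorem}\label{th:lower}
For every $n\ge2$, some NFA with $n$ states over three letters recognizes two
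\FO-separable languages that have no $\Sigma_{n-1}$ separator, and no separator of
rank less than $n-1$.
\end{theorem}

A complete deterministic automaton recognizes both its language and the
complement. So Theorem~\ref{th:main} also applies to definability.

\begin{corollary}
If the language of a complete deterministic automaton with $n\ge2$ states is
\FO-definable, then it is $\Sigma_n$, it has rank $O(n\log n)$, and a sentence
defining it can be computed in polynomial time.
\end{corollary}

\section{Separation Algorithm}\label{sec:algo}

We first state a criterion for separability, and then show how to test it in
polynomial space.

\subsection{The criterion}

For the rest of the paper, $M$ is the least monoid of relations that contains
$\alpha(A^*)$ and is closed under $s\mapsto s^\sharp$. A \emph{witness} is an
element of $M$ that meets both $C_0$ and $C_1$.

\begin{proposition}\label{p:criterion}
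The languages $L_0$ and $L_1$ are \FO-separable if and only if there is no witness.
\end{proposition}

This is the criterion of~\cite{Hen,PZ16}, phrased for automata.
Sections~\ref{sec:sound} and~\ref{sec:complete} prove it without using these works.

Let $M_0=\alpha(A^*)$, and let $M_{h+1}$ be the monoid generated by $M_h$ and the
relations $s^\sharp$ with $s\in M_h$. Then $M=\bigcup_hM_h$. The space bound rests
on the following statement.

\begin{proposition}\label{p:nesting}
We have $M=M_n$.
\end{proposition}

\begin{proof}[Proof of Item 1 of Theorem~\ref{th:main}]
We show that membership in $M_h$, for $h\le n$, can be tested in polynomial
space. A relation takes $n^2$ bits. The relation $s^\sharp$ is the union of the
$s^i$ for $2^{n^2}\le i<2^{n^2+1}$, so it can be computed in space $O(n^2)$.

Consider the graph on all relations with an edge from $x$ to $xg$ for each
generator $g$ of $M_h$. A relation lies in $M_h$ if and only if it is reachable
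from the identity. Savitch's algorithm~\cite{Sav} decides this in space $O(n^4)$,
given a test for edges. For $h=0$, edges are read from the automaton. For $h>0$,
they are tested by enumerating all relations $s$ and calling the procedure for
$M_{h-1}$. There are $n+1$ levels of calls, so the total space is polynomial.

By Proposition~\ref{p:nesting}, \emph{membership in $M$ is decidable in polynomial
space}. It remains to enumerate all relations in search of a witness, and to apply
Proposition~\ref{p:criterion}.

The problem is \PSPACE-hard for deterministic automata by~\cite{CH}, and for
morphisms into finite monoids by~\cite[Section~3]{PZ18}. Semigroups differ from
monoids only in the treatment of the empty word, which can be checked directly.
\end{proof}

\subsection{Bounding the nesting}

We now prove Proposition~\ref{p:nesting}.

\begin{lemma}\label{lem:sharp}
If $s^\sharp\ne s^\omega$, then $\nu(s^\sharp)<\nu(s)$.
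\end{lemma}

\begin{proof}
We first compute $\nu(e)$ for an idempotent relation $e$. Call $z$ a \emph{loop} of
$e$ if $(z,z)\in e$. For loops $z,z'$, write $z\sim_ez'$ if $e$ contains $(z,z')$
and $(z',z)$. This is an equivalence. Since $e=e^{n+1}$, the pigeonhole principle
shows that every $(p,q)\in e$ \emph{passes through} some loop $z$, meaning that
$(p,z),(z,q)\in e$. Two pairs of a fooling set cannot pass through equivalent
loops. Conversely, choosing one pair $(z,z)$ in each class gives a fooling set.
Hence $\nu(e)$ is the number of classes of $\sim_e$.

Now let $e=s^\omega$ and $f=s^\sharp$. They have the same loops, because
$(z,z)\in s^i$ implies $(z,z)\in s^{i\omega}=e$. As $e\subseteq f$, the equivalence
$\sim_e$ refines $\sim_f$. Thus $\nu(f)\le\nu(e)\le\nu(s)$. Assume that
$\nu(f)=\nu(s)$. Then the two equivalences coincide, and we show that $f=e$.

Let $z$ be a loop. Choose $z'$ with $(z,z')\in s$ and $(z',z)\in s^{\omega-1}$.
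Then $z'$ is a loop, $(z,z')\in s^{\omega+1}$ and $(z',z)\in s^{2\omega-1}$. So
$z\sim_fz'$, and therefore $(z',z)\in e$. It follows that
$(z,z)\in s^{\omega+1}$. Every pair of $e$ passes through a loop, so
$e\subseteq e\,s^{\omega+1}e=s^{\omega+1}$. Multiplying repeatedly by $s$ gives
\[
  s^\omega\subseteq s^{\omega+1}\subseteq\dots\subseteq s^{2\omega}=s^\omega,
\]
and hence $f=e$.
\end{proof}

We prove by induction on $h$ that every $t\in M_{h+1}\setminus M_h$ satisfies
$\nu(t)\le n-h-1$. Such a $t$ has a factor $s^\sharp\notin M_h$ with $s\in M_h$.
Since $s^\omega\in M_h$, Lemma~\ref{lem:sharp} gives
$\nu(t)\le\nu(s^\sharp)<\nu(s)$. If $h=0$, then $\nu(s)\le n$. If $h>0$, then
$s\notin M_{h-1}$, since otherwise $s^\sharp\in M_h$. So $\nu(s)\le n-h$ by
induction. This proves the bound. For $h=n$ it says that $M_{n+1}=M_n$, and
Proposition~\ref{p:nesting} follows.

\section{Soundness of the Algorithm}\label{sec:sound}

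Here we show that a witness rules out separability. For a set $W$ of words, put
$\alpha[W]=\bigcup_{w\in W}\alpha(w)$.

\begin{lemma}\label{lem:sound}
For all $s\in M$ and $k\ge0$, some $\equiv_k$-class $W$ satisfies
$s\subseteq\alpha[W]$.
\end{lemma}

\begin{proof}
The property is clear for $s\in\alpha(A^*)$. It is preserved by products, because
$\equiv_k$ is a congruence. Suppose that $s\subseteq\alpha[W]$, and let
$m=\max(\omega,2^k)$. Then $s^\sharp\subseteq\alpha[\bigcup_{i\ge m}W^i]$, and all
words of $\bigcup_{i\ge m}W^i$ are equivalent by Fact~\ref{f:logic}.
\end{proof}

If there is a witness, then for every $k$ some $\equiv_k$-class meets both $L_0$ and
$L_1$. So there is no separator.

\section{Completeness of the Algorithm}\label{sec:complete}

We now construct separators. The sentences that we build do not compute
$\alpha(w)$, which need not be possible. They compute an upper bound for it in $M$.

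A \emph{labelling} is a set of pairs $(w,s)\in A^*\times M$, written $w\vdash s$,
such that
\begin{itemize}
\item $w\vdash s$ implies $\alpha(w)\subseteq s$, and
\item $w\vdash s$ and $s\subseteq s'\in M$ imply $w\vdash s'$.
\end{itemize}
When $w\vdash s$, we call $s$ a \emph{label} of $w$. The labelling is \emph{total}
if every word has a label. It \emph{has rank $k$} if all the languages
$\{w\mid w\vdash s\}$ have rank at most $k$, and it \emph{is $\Sigma_m$} if they
are all $\Sigma_m$.

\begin{proposition}\label{p:total}
There is a total labelling of rank $6\lfloor n\log_2(n+1)\rfloor+8$.
\end{proposition}

Let us first draw the consequences. Given a total labelling, consider the language
\begin{equation}\label{eq:sep}
  K=\{w\mid w\vdash s\text{ for some $s$ with }s\cap C_1=\emptyset\}.
\end{equation}
It is disjoint from $L_1$. Every word of $L_0$ has a label, and this label meets
$C_0$. If there is no witness, the label avoids $C_1$, so $L_0\subseteq K$. This
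completes the proof of Proposition~\ref{p:criterion} and gives Item 2 of
Theorem~\ref{th:main}.

We prove Proposition~\ref{p:total} in the next two subsections. The third one
turns the construction into a short sentence.

\subsection{Descending from one ideal to the next}

Let $\vdash$ be a labelling and $I$ an ideal of $M$. An \emph{$I$-block} is a
nonempty word with a label in $I$. We say that $\vdash$ \emph{covers} $I$ if every
word with no label is a concatenation of one or more $I$-blocks. Thus a labelling
is total when it covers the empty ideal.

For $m\ge1$, write $w\vdash^ms$ if $s\in M$ and $w=w_1\cdots w_l$ with
$1\le l\le m$, where $w_i\vdash s_i$ and $s_1\cdots s_l\subseteq s$. This is again
a labelling.

Call $x\in M$ \emph{closed} if no element of $MxM$ strictly contains $x$. Among the
elements of $MxM$ that contain a given $x$, any maximal one is closed. Therefore
\emph{every $I$-block has a closed label in $I$}.

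A pair $(I,J)$ of ideals with $J\subseteq I$ is a \emph{step} if, for all
$x,y,y',z\in I$ with $y$ and $y'$ closed,
\begin{equation}\label{eq:step}
  xyy'z\notin J\quad\Longrightarrow\quad y\in yy'M\ \text{ and }\ y'\in Myy'.
\end{equation}
Given a step $(I,J)$ and a labelling $\vdash$, a \emph{drop} is a nonempty word $d$
such that $d\vdash^4s$ for some $s\in J$. A word is \emph{clean} if none of its
factors is a drop.

\begin{proposition}\label{p:step}
Let $(I,J)$ be a step, and let $\vdash$ cover $I$. There is a labelling $\vdash'$
with the following properties.
\begin{enumerate}
\item It covers $J$, and every word that is not clean has a prefix which is a
  $J$-block for $\vdash'$.
\item If $\vdash$ has rank $k$, then $\vdash'$ has rank $k+6$. If $\vdash$ is
  $\Sigma_m$ with $m\ge1$, then $\vdash'$ is $\Sigma_{m+1}$.
\end{enumerate}
\end{proposition}

The proof uses two lemmas. The first is the only place in this section where the
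operation $\sharp$ is needed. For $y,y'\in M$, let
\[
  H(y,y')=\{h\in M\mid hM=yM\text{ and }Mh=My'\}.
\]

\begin{lemma}\label{lem:H}
Some element of $M$ contains every element of $H(y,y')$.
\end{lemma}

\begin{proof}
Assume that $H=H(y,y')$ is nonempty, so that it is an $\mathcal H$-class. Fix
$h_0\in H$, and for each $h\in H$ choose $g_h\in M$ with $h_0g_h=h$. By Green's
lemma, right multiplication by $g_h$ permutes $H$. So $g_h^\omega$ acts on $H$ as
the identity, and $g_h^{\omega+1}$ acts as $g_h$. Consider
$h_0\prod_{h\in H}g_h^\sharp\in M$, with the factors in any order. It contains each
$h\in H$: select $g_h^{\omega+1}$ in the factor $g_h^\sharp$, and the $\omega$-th
power in all other factors.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $(I,J)$ be a step. Let $w_0\cdots w_{m+1}$ be a clean word, where
$w_i\vdash y_i\in I$, the words $w_2,\dots,w_{m-1}$ are nonempty, $m\ge3$, and
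$y_1,\dots,y_m$ are closed. Then $y_i\cdots y_l\in H(y_i,y_l)$ for all
$1\le i\le l\le m$.
\end{lemma}

\begin{proof}
Any four consecutive $w_i$ form a nonempty word, which is not a drop. So the
product of their labels is outside $J$. By~\eqref{eq:step}, we have
$y_l\in y_ly_{l+1}M$ and $y_{l+1}\in My_ly_{l+1}$ for $1\le l<m$. The first
property gives $y_i\cdots y_lM=y_i\cdots y_{l+1}M$, so $y_i\cdots y_lM=y_iM$ by
induction on $l$. The argument for left ideals is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
For $s\in M$, write $w\vdash_\circ s$ if one of the following holds.
\begin{enumerate}
\item[(a)] $w\vdash^5s$.
\item[(b)] The word $w$ is clean and $w=u_1u_2\,v\,u_3u_4$, where $v$ has no label
  for $\vdash$, we have $u_i\vdash x_i\in I$ for $1\le i\le4$, the labels $x_2$ and
  $x_3$ are closed, and $x_1hx_4\subseteq s$ for all $h\in H(x_2,x_3)$.
\end{enumerate}
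Let $\vdash'$ be $\vdash_\circ^3$.

We check that $\vdash_\circ$ is a labelling. Only the inclusion
$\alpha(w)\subseteq s$ in Case~(b) needs an argument. Since $\vdash$ covers $I$,
the word $v$ is a concatenation of $I$-blocks. Choose closed labels in $I$ for
them, and let $t$ be the product of these labels. Lemma~\ref{lem:smooth} gives
$x_2tx_3\in H(x_2,x_3)$. Hence $\alpha(w)\subseteq x_1(x_2tx_3)x_4\subseteq s$.

Next, every clean word $w$ has a label for $\vdash_\circ$. Indeed, suppose that
Case~(a) provides none. Then $w$ is a concatenation of at least six $I$-blocks. Let
$u_1,u_2$ be the first two and $u_3,u_4$ the last two, each with a closed label in
$I$. The remaining word $v$ has no label, since otherwise Case~(a) would apply. By
Lemma~\ref{lem:H}, some $s\in M$ satisfies Case~(b).

Now let $w$ be a word that is not clean. Its shortest prefix that is not clean has
the form $w_0d$, where $w_0$ is clean and $d$ is a drop. For $\vdash_\circ$, the
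word $w_0$ has a label, and $d$ has a label in $J$ by Case~(a). So $w_0d$ is a
$J$-block for $\vdash_\circ^2$. Repeating this on the rest of the word gives
$w=b_1\cdots b_lw'$, where $l\ge1$, each $b_i$ is such a block, and $w'$ is clean.
Then $b_1,\dots,b_l$ and $b_lw'$ are all $J$-blocks for $\vdash'$. This proves
Item 1.

For Item 2, apply Fact~\ref{f:logic}. The set of drops has rank at most $k+2$, so
the set of clean words has rank at most $k+4$. A concatenation of five languages of
rank $k$ has rank at most $k+3$. Thus $\vdash_\circ$ has rank $k+4$, and $\vdash'$
has rank $k+6$. The only negations occur in ``$w$ is clean'' and ``$v$ has no
label''. When $\vdash$ is $\Sigma_m$, both are applied to $\Sigma_m$ languages.
\end{proof}

\subsection{A short chain of ideals}

It remains to go from $M$ to $\emptyset$ in few steps. For injective tuples
$\bar p,\bar q$ of the same length, write $\bar p\preceq\bar q$ if some element of
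$M$ contains all pairs $(p_i,q_i)$. This is a preorder, since $M$ is a monoid.
Every fooling set $(\bar p,\bar q)$ of an element of $M$ satisfies
$\bar p\preceq\bar q$. The next lemma is our tool for recognizing steps.

\begin{lemma}\label{lem:loop}
Let $y,y'\in M$ be closed, with maximal fooling sets $(\bar z_1,\bar z_2)$ and
$(\bar z_2,\bar z_3)$ respectively. If $\bar z_3\preceq\bar z_1$, then
$y\in yy'M$ and $y'\in Myy'$.
\end{lemma}

\begin{proof}
Let $t\in M$ lead from $\bar z_3$ to $\bar z_1$, entry by entry. Then $y't$ leads
from $\bar z_2$ to $\bar z_1$, and $ty$ leads from $\bar z_3$ to $\bar z_2$.
Fact~\ref{f:maximal} gives $y\subseteq yy'ty$ and $y'\subseteq y'tyy'$. Both
inclusions are equalities, because $y$ and $y'$ are closed.
\end{proof}

For injective $r$-tuples $\bar p\preceq\bar q$, let $[\bar p,\bar q]$ be the set of
injective $r$-tuples $\bar z$ with $\bar p\preceq\bar z\preceq\bar q$. Define the
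\emph{weight}
\[
  \wt(\bar p,\bar q)=2^{n-r}\,(n-r)!\;\bigl|[\bar p,\bar q]\bigr|\ \ge\ 1 .
\]
Weights have two properties.
\begin{itemize}
\item[(W1)] \emph{Restricting a fooling set to a factor does not increase its
  weight}, when all factors are in $M$. Indeed, with the notation of
  Fact~\ref{f:restrict}, we have
  $[\bar z_{l-1},\bar z_l]\subseteq[\bar p,\bar q]$.
\item[(W2)] \emph{Appending a pair to a fooling set divides its weight by at least
  two.} Indeed, deleting the last entry maps $[\bar pp,\bar qq]$ to
  $[\bar p,\bar q]$, and each tuple has at most $n-r$ preimages.
\end{itemize}
For $j\ge0$, let
\[
  I_j=\{s\in M\mid\text{every fooling set of $s$ has weight at least }2^j\}.
\]
By (W1), each $I_j$ is an ideal, and clearly $M=I_0\supseteq I_1\supseteq\cdots$.
Put $D=\lfloor n\log_2(n+1)\rfloor+1$. Every relation has the fooling set of size
$0$. Its weight is $2^nn!$, which is at most $(n+1)^n<2^D$ by the inequality of
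arithmetic and geometric means. Hence $I_D=\emptyset$.

\begin{lemma}\label{lem:chain}
Each pair $(I_j,I_{j+1})$ is a step.
\end{lemma}

\begin{proof}
Let $x,y,y',z\in I_j$, with $y,y'$ closed and $xyy'z\notin I_{j+1}$. The product
has a fooling set $(\bar z_0,\bar z_4)$ of weight less than $2^{j+1}$. Restrict it
to fooling sets $(\bar z_{l-1},\bar z_l)$ of the four factors. By (W1) and the
definition of $I_j$,
\[
  2^j\le\wt(\bar z_{l-1},\bar z_l)\le\wt(\bar z_0,\bar z_4)<2^{j+1}
  \qquad(1\le l\le4).
\]
These four fooling sets are maximal, since by (W2) an extension would have weight
less than $2^j$. Moreover, each of the sets $[\bar z_0,\bar z_1]$ and
$[\bar z_3,\bar z_4]$ is a subset of $[\bar z_0,\bar z_4]$ with more than half of
its elements. So they share a tuple $\bar z$, and
$\bar z_3\preceq\bar z\preceq\bar z_1$. Lemma~\ref{lem:loop} now
gives~\eqref{eq:step}.
\end{proof}

We can now prove Proposition~\ref{p:total}. Write $w\vdash_0s$ if $|w|\le1$ and
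$\alpha(w)\subseteq s\in M$. This labelling has rank $2$ and covers $I_0$. For
$j<D$, let $\vdash_{j+1}$ be obtained from $\vdash_j$ by applying
Proposition~\ref{p:step} to $(I_j,I_{j+1})$. Then $\vdash_D$ is total and has rank
$6D+2$, as required.

\subsection{Separators of polynomial size}\label{sec:size}

We prove Item 3 of Theorem~\ref{th:main} by writing a short sentence for the
language~\eqref{eq:sep} associated with $\vdash_D$.

\head{Auxiliary variables.} We allow Boolean variables, and variables ranging over
the $|w|+1$ cuts of the word $w$. On words of length at least two, both can be
simulated in \FO{} with linear overhead. A Boolean is a position, read as true when
it equals one fixed position. A cut is the position that follows it, together with
a Boolean that is set for the last cut. Shorter words are handled by a separate
sentence of size $O(|A|)$. A relation is represented by $n^2$ Boolean variables.

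\head{Conditions on relations.} The definitions of $\vdash_j$ and of $K$ use
products and inclusions of relations, membership in $M$ and in $I_j$, closedness,
and membership in $H(x_2,x_3)$. We saw in Section~\ref{sec:algo} that membership in
$M$ is in \PSPACE. The other conditions reduce to it by enumerating and counting
relations and tuples, so they are in \PSPACE{} as well. By the reduction of
Stockmeyer and Meyer~\cite{SM}, each condition is expressed by a quantified Boolean
formula whose free variables are the bits of its arguments. These formulas can be
computed from the automaton in polynomial time.

\head{Unfolding the definition.} Let $P_j(\bar x)$ state that the factor between
two cuts has a given label for $\vdash_j$, where $\bar x$ lists the cuts and the
bits of the label. The proof of Proposition~\ref{p:step} defines $P_{j+1}$ by a
formula of polynomial size with a bounded number of occurrences of $P_j$. Plain
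substitution would give exponential size, so we use the method of~\cite{FR,BJ}.

Let $T_j(\bar x,\beta)$ state that $\beta$ is the truth value of $P_j(\bar x)$. In
prenex form, $T_{j+1}$ reads
$\mathsf Q\;\psi\bigl(P_j(\bar t_1),\dots,P_j(\bar t_c)\bigr)$, where $\mathsf Q$ is
a quantifier prefix, $\psi$ is quantifier-free and $c$ is a constant. This is
equivalent to
\[
  \mathsf Q\;\exists\beta_1\cdots\exists\beta_c\,\Bigl(\psi(\beta_1,\dots,\beta_c)\wedge
  \forall\bar z\,\forall\gamma\,\Bigl(\bigvee_{i\le c}(\bar z=\bar t_i\wedge\gamma=\beta_i)
  \rightarrow T_j(\bar z,\gamma)\Bigr)\Bigr),
\]
in which $T_j$ occurs once. Each of the $D$ steps therefore adds only polynomially
many symbols. We obtain $T_D$, and then a sentence for $K$, in polynomial time.

\section{Quantifier Alternation}\label{sec:alt}

In this section we prove Item 4 of Theorem~\ref{th:main} and
Theorem~\ref{th:lower}.

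\subsection{Upper bound}

In view of~\eqref{eq:sep}, it is enough to prove the following.

\begin{proposition}
There is a total $\Sigma_n$ labelling.
\end{proposition}

Long concatenations cost no alternation, so we can use the coarser ideals
$N_r=\{s\in M\mid\nu(s)\le r\}$. We show, for $r=n-1,\dots,1$, that some
$\Sigma_{n+1-r}$ labelling covers $N_r$. We then make the last one total at no
further cost.

\head{Covering $N_{n-1}$.} Let $G$ be the monoid of those elements of $M$ that
contain a permutation of $Q$. For $s\in G$, the relation $s^\omega=s^{n!\,\omega}$
contains the identity. So $s^\sharp$ contains both the identity and $s$. It follows
that $g=\prod_{s\in G}s^\sharp\in M$ contains every element of $G$.

Let $B=\{a\in A\mid\alpha(a)\in G\}$. A fooling set of size $n$ is a permutation,
so $\alpha(a)\in N_{n-1}$ for $a\notin B$. Give the label $g$ to the words of
$B^*$, and the label $g\,\alpha(a)\,g$ to the words of $B^*aB^*$ for $a\notin B$,
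together with all larger elements of $M$. This is a $\Sigma_2$ labelling. It covers
$N_{n-1}$, because a word outside $B^*$ is a concatenation of words of the second
kind.

\head{From $N_r$ to $N_{r-1}$.} Let $2\le r\le n-1$. Let $J_r$ be the set of
$s\in N_r$ such that $\bar q\not\preceq\bar p$ for every fooling set
$(\bar p,\bar q)$ of $s$ of size $r$. If a fooling set satisfies
$\bar q\preceq\bar p$, then all the tuples of its restrictions are equivalent for
$\preceq$. Hence $J_r$ is an ideal.

The pair $(N_r,J_r)$ is a step. Indeed, let $x,y,y',z\in N_r$ with
$xyy'z\notin J_r$. The product has a fooling set $(\bar z_0,\bar z_4)$ of size $r$
with $\bar z_4\preceq\bar z_0$. Its restrictions have size $r$, so they are
maximal, and $\bar z_3\preceq\bar z_1$. If $y$ and $y'$ are closed,
Lemma~\ref{lem:loop} applies.

Furthermore, a product of $n!$ elements of $J_r$ lies in $N_{r-1}$. Otherwise, a
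fooling set of size $r$ would restrict to a strictly increasing chain of $n!+1$
injective $r$-tuples, and there are at most $n!$ such tuples.

Now take a $\Sigma_m$ labelling that covers $N_r$. Proposition~\ref{p:step} gives a
$\Sigma_{m+1}$ labelling $\vdash$ that covers $J_r$. The labelling
$\vdash^{2\cdot n!}$ is still $\Sigma_{m+1}$. A word that it does not label is a
concatenation of more than $2\cdot n!$ blocks for $J_r$ and $\vdash$. Group these
into packets of between $n!$ and $2\cdot n!$ blocks. Each packet is an
$N_{r-1}$-block for $\vdash^{2\cdot n!}$, so this labelling covers $N_{r-1}$.

\head{From $N_1$ to a total labelling.} We now have a $\Sigma_n$ labelling $\vdash$
that covers $N_1$. If $x\in N_1$ contains $(p,q)$ and $(p',q')$, it also contains
$(p,q')$ and $(p',q)$. So $x$ is the Cartesian product of its domain and its image.
For $x,x'\in N_1$ and $t\in M$, the relation $xtx'$ is then either empty or equal
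to $\operatorname{dom}(x)\times\operatorname{im}(x')$. In particular, $xMx'$ has a
largest element.

Extend $\vdash$ by giving this element, and all larger elements of $M$, as labels
to every word $uvu'$ with $u\vdash x$ and $u'\vdash x'$. The result is a labelling,
since $\alpha(v)\in M$, and it is $\Sigma_n$. It is total, since a word with no
label for $\vdash$ is a concatenation of at least two $N_1$-blocks. This proves the
proposition.

\subsection{Lower bound}

We now prove Theorem~\ref{th:lower}. Let $A=\{a,b,c\}$. The \emph{height} of a word
is its number of $a$'s minus its number of $b$'s. Put $d_i=b$ for odd $i$, and
$d_i=a$ for even $i$. For a parameter $N$, define
\[
  u_1=c^{2N},\qquad v_1=c^Nac^N,\qquad
  u_{i+1}=(v_id_i)^{2N},\qquad v_{i+1}=(v_id_i)^N\,u_id_i\,(v_id_i)^N .
\]
By induction, $u_i$ has height $0$ and $v_i$ has height $\eta_i=(-1)^{i+1}$. Also,
the heights of all their prefixes lie in the set $Q_i$ given by $Q_1=\{0,1\}$ and
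$Q_{i+1}=Q_i\cup(Q_i-\eta_i)$. This set is an interval of $i+1$ integers, and it
does not depend on $N$.

Take the automaton with states $Q_{n-1}$ in which $a$ adds $1$, $b$ subtracts $1$
and $c$ does nothing. Transitions that would leave the interval are omitted. The
initial state is $0$. The final state is $0$ for $L_0$ and $\eta_{n-1}$ for $L_1$.
Then $u_{n-1}\in L_0$ and $v_{n-1}\in L_1$ for all $N$.

Each $s=\alpha(w)$ is a partial translation, so $s$ is idempotent or $s^n$ is
empty. In both cases $s^\sharp=s^\omega$, so $M=\alpha(A^*)$. No partial function is
a witness, and hence $L_0$ and $L_1$ are \FO-separable.

\begin{claim}
Let $\varphi$ be a $\Sigma_i$ formula. For all large $N$ and all words $w,w'$, if
$\varphi$ holds in $wu_iw'$ with its free variables placed in $w$ and $w'$, then it
holds in $wv_iw'$ with the same placement.
\end{claim}

\begin{proof}
For $i=1$, inserting a letter preserves existential formulas. Now let $\varphi$ be
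$\Sigma_{i+1}$ and of rank $k$. On nonempty words it is equivalent to
$\exists z_1\cdots\exists z_m\,\psi$, where $\neg\psi$ is $\Sigma_i$. Take
$N\ge2^k+m+1$, large enough for the claim to hold for $\neg\psi$.

Suppose that $\varphi$ holds in $w(v_id_i)^{2N}w'$, and fix suitable
$z_1,\dots,z_m$. One of the copies of $v_id_i$ numbered $N+1,\dots,N+m+1$ contains
none of them. By the claim for $\neg\psi$, in contrapositive form, $\psi$ remains
true when we replace this copy by $u_id_i$. So $\varphi$ holds in
$w(v_id_i)^l\,u_id_i\,(v_id_i)^{l'}w'$ for some $l,l'\ge2^k$. By
Fact~\ref{f:logic}, applied with the free variables marked in the letters of $w$
and $w'$, we may replace both $l$ and $l'$ by $N$.
\end{proof}

By the claim, a $\Sigma_{n-1}$ sentence that is true on $L_0$ is true on $v_{n-1}$
for large $N$. So it is not a separator. Every sentence of rank at most $n-2$ is
$\Sigma_{n-1}$, and Theorem~\ref{th:lower} follows.

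The monoid $\alpha(A^*)$ consists of translations restricted to intervals, so it
has $O(n^3)$ elements. In terms of a recognizing semigroup $S$, the worst-case rank
therefore lies between $\Omega(|S|^{1/3})$ and $O(|S|\log|S|)$.

\section{Infinite Words}\label{sec:inf}

The labellings $\vdash_j$ also give small separators for infinite words. Consider a
B\"uchi automaton with a set $Q$ of $n$ states and accepting states $F$. Let
$L_0,L_1$ be the languages that it accepts from two sets $R_0,R_1$ of initial
states. As before, two automata are handled by disjoint union.

\begin{theorem}\label{th:inf}
Deciding whether $L_0$ and $L_1$ are \FO-separable is \PSPACE-complete. If they
are, they have a separator of rank $O(n\log n)$, and a separator can be computed in
polynomial time.
\end{theorem}

\subsection{Separation algorithm}

Consider the NFA on $Q\times\{0,1\}$ that simulates the B\"uchi automaton and sets
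its flag to $1$, permanently, when it enters a state of $F$. From now on,
$\alpha$, $M$, $I_j$, $D$ and $\vdash_j$ refer to this NFA.

Every $s\in M$ has two properties, since both are preserved by products and unions.
First, no pair of $s$ lowers the flag. Second, $((p,1),(q,1))\in s$ if and only if
$((p,0),(q,\beta))\in s$ for some $\beta$. We may thus view $s$ as a graph on $Q$,
with an edge from $p$ to $q$ for each pair $((p,0),(q,\beta))\in s$, called
\emph{marked} if $\beta=1$. An edge of a product comes from a path through the
factors, and it is marked when this path uses a marked edge.

For $s_1,s_2,\ldots\in M$, let $\langle s_1,s_2,\dots\rangle$ be the set of states
that start an infinite path whose $i$-th edge is in $s_i$ and which has infinitely
many marked edges. This set is monotone in the $s_i$. It does not change when we
group consecutive terms into finite products. For an infinite word
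$w=w_1w_2\cdots$, the set $\langle\alpha(w_1),\alpha(w_2),\dots\rangle$ is the set
$\Acc(w)$ of states from which $w$ is accepted. We write $se^\infty$ for
$\langle s,e,e,\dots\rangle$.

\begin{proposition}\label{p:inf}
The languages $L_0$ and $L_1$ are \FO-separable if and only if there are no
$s,e\in M$ such that $se^\infty$ meets both $R_0$ and $R_1$.
\end{proposition}

This is the analogue for automata of the criterion of~\cite{PZ16} for infinite
words. It can be tested in polynomial space, since membership in $M$ can. For
hardness, append to two languages of finite words an infinite repetition of a new
letter. This preserves separability by relativization, and inseparability by
Fact~\ref{f:logic}. It remains to prove the proposition and the bounds on
separators.

\subsection{Soundness}

Suppose that $se^\infty$ meets $R_0$ and $R_1$, and let $k\ge1$.
Lemma~\ref{lem:sound} gives $\equiv_k$-classes $U,V$ with $s\subseteq\alpha[U]$ and
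$e\subseteq\alpha[V]$. Since $e$ has a marked edge, $V$ is not the class
$\{\varepsilon\}$, so its words are nonempty. Take a path showing that $se^\infty$
meets $R_i$, and realize each of its edges by a word of $U$ or $V$. This gives a
word of $L_i$ in $UVVV\cdots$. All words of $UVVV\cdots$ are $\equiv_k$-equivalent.
So no sentence of rank $k$ is a separator.

\subsection{Completeness}

An infinite word $w$ is \emph{$j$-rich} if each of its suffixes begins with an
$I_j$-block for $\vdash_j$. We say that $(s,e)\in M^2$ \emph{describes} $w$ if, for
some $j<D$, the word $w$ is $j$-rich and $w=uu_0u_1w'$, where
\begin{enumerate}
\item $u_0u_1w'$ is clean for $\vdash_j$ and the step $(I_j,I_{j+1})$;
\item $u\vdash_Ds_0$, $u_0\vdash_jy_0\in I_j$ and $u_1\vdash_jy_1\in I_j$, with
  $y_1$ closed;
\item $s=s_0y_0$, and $e$ is an idempotent such that $eM=y_1M$.
\end{enumerate}

\begin{lemma}
Every infinite word $w$ is described by some pair. If $(s,e)$ describes $w$, then
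$\Acc(w)\subseteq se^\infty$.
\end{lemma}

\begin{proof}
The word $w$ is $0$-rich and is not $D$-rich. Choose $j$ such that it is $j$-rich
but not $(j+1)$-rich. Some suffix of $w$ then has no prefix that is an
$I_{j+1}$-block for $\vdash_{j+1}$. By Item 1 of Proposition~\ref{p:step}, this
suffix is clean. Taking two successive blocks at its beginning gives a
decomposition that satisfies Conditions 1 and 2.

Now consider any $j$ for which $w$ is $j$-rich, and any decomposition that
satisfies these two conditions. Cut $w'$ into $I_j$-blocks, with closed labels
$y_2,y_3,\ldots\in I_j$. By Ramsey's theorem, the sequence $y_1,y_2,\dots$ can be
grouped into products $h_0,f,f,\dots$ with $f$ idempotent. Put $h=h_0f$, so that
$hf=h$. The products $h$ and $f$ end with the same label $y_l$. So
Lemma~\ref{lem:smooth} gives $hM=y_1M$ and $Mh=My_l=Mf$.

Write $f=t'h$ with $t'\in M$. Then $h=ht'h$, so $ht'$ is an idempotent with
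$ht'M=y_1M$. Condition 3 can therefore be met, which proves the first assertion.

Let $e$ be any idempotent with $eM=y_1M$, and write $e=ht$ with $t\in M$. We have
$h=eh=hth$, and so $f=t'hth=fth$. With $h'=ft$, this gives $hh'=e$ and $h'h=f$.
Hence
\[
  \Acc(w)\subseteq\langle s,y_1,y_2,\dots\rangle=\langle s,h,f,f,\dots\rangle
  =\langle s,h,h',h,h',\dots\rangle=se^\infty .\qedhere
\]
\end{proof}

Let $K$ be the set of infinite words described by a pair $(s,e)$ such that
$se^\infty$ avoids $R_1$. By the lemma, $K$ is disjoint from $L_1$. If no set
$se^\infty$ meets both $R_0$ and $R_1$, the lemma also gives $L_0\subseteq K$.

The definition of $K$ adds a bounded number of nested quantifiers over positions to
the labellings $\vdash_j$, applied to finite factors. So $K$ has rank $O(n\log n)$.
The definition uses each $\vdash_j$ a bounded number of times for each of the $D$
choices of $j$, and its conditions on relations are in \PSPACE. As in
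Section~\ref{sec:size}, a sentence for $K$ can thus be computed in polynomial time.
This proves Proposition~\ref{p:inf} and Theorem~\ref{th:inf}.

\section{Conclusion}

First-order separation is \PSPACE-complete on finite and infinite words, and
separators of polynomial size can be written down in polynomial time. On finite
words, $\Sigma_n$ is exactly the level needed for automata with $n$ states.

One gap remains. We have shown that the worst-case quantifier rank lies between
$n-1$ and $O(n\log n)$, but we have not determined whether it is linear. The
logarithm comes from the factor $(n-r)!$ in the weights, which accounts for the
order in which pairs are appended to a fooling set. For semigroups the gap is
wider, from $\Omega(|S|^{1/3})$ to $O(|S|\log|S|)$. It would also be interesting to
know how large separators must be in linear temporal logic, where the compression
of Section~\ref{sec:size} is not available.

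\end{document}
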